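\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\om}{\omega}
\newcommand{\I}{\mathcal I}
\newcommand{\U}{\mathcal U}

\begin{document}

\title{\bf Escaping orbits in the analytic quasi-periodic Fermi--Ulam model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
A ball bounces between a fixed wall and a wall in analytic quasi-periodic motion. Its speed is known to stay bounded when the frequencies are Diophantine. We prove that this hypothesis cannot be dropped: for almost every analytic wall and a Baire generic frequency vector, there are orbits whose speed tends to infinity. With two nearly resonant frequencies, the speed can be multiplied in each beat period by an explicit factor which does not depend on the size of the splitting.

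\section{Introduction}

In \cite{BB} Berti and Bolle studied isochronous systems with fast and slow frequencies. They showed that the drift along the slow directions is governed by the way the action depends on the slow angles. Its exponentially small dependence on the fast angle serves only to hold a variational gluing in place. Here we answer a question on Ulam's model of Fermi acceleration, where a similar division of roles appears.

A ball moves freely on a line. It is reflected elastically by a fixed wall at $y=0$ and by a moving wall at $y=a(t)$, where
\begin{equation}\label{wall}
a(t)=\exp g(A+\om t),\qquad g:\T^d\to\R,\quad \T^d=\R^d/\Z^d,\quad d\ge2 .
\end{equation}
We call $A$ the phase, and we rescale time so that $\om\in S^{d-1}$. An orbit is {\it escaping} if its speed tends to infinity.

Ulam \cite{U} asked whether a periodic wall can accelerate the ball indefinitely. A smooth one cannot, because of KAM curves \cite{P}, \cite{LL}, although some invariant curves may break \cite{LM}. A non-smooth one can \cite{Z1}. Zharnitsky \cite{Z2} proved that every orbit has bounded speed when $g$ is analytic and $\om$ is Diophantine; see \cite{CZ}, \cite{LZ} for the analogous results on oscillators. Kunze and Ortega \cite{KO} considered arbitrary rationally independent frequencies and proved that, for almost every phase, the escaping orbits have measure zero. These results leave open whether an analytic quasi-periodic wall can have any escaping orbit, or even any unbounded one.\footnote{We recall an announcement of $C^\infty$ examples with Liouville frequencies, we believe by Z. Ma and J. Liang, but cannot give a reference. We claim no priority for the mere existence of a smooth example. We know of no analytic example and of no result for typical walls.}

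We prove that escaping orbits exist, and that for generic frequencies they are the rule ({\it theorem \ref{main}}). Add to any analytic $g_0$ a random Fourier series whose coefficients decay as fast as one likes. Then almost surely, for a dense $G_\delta$ set of frequencies and for every phase, there are escaping orbits. The same holds for a Baire generic analytic pair $(g,\om)$. Above a fixed threshold, the speed can in fact be made to rise and fall in any prescribed order. {\it Theorem \ref{fast}} gives the rate of acceleration near a resonance.

Let us describe the mechanism. If $\om$ is close to a rational direction $\om_0$, the problem has three time scales: the bounces, the oscillation of the wall, and the beat of a slow angle $s=k\cdot(A+\om t)$, where $k\in\Z^d$ and $k\cdot\om_0=0$. Freezing $s$ gives a wall $a_s$ of some period $T$. A ball with action $c$ makes about $c\,\tau(s)$ round trips per period, where $\tau(s)=\int_0^Ta_s^{-2}dt$. The proof rests on three points.

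($i$) Inside a resonance zone of $a_s$ the action can be changed by a small step. The step is limited by the splitting in the fast angle, for which we have no lower bound. Since $s$ is slow, there is time for as many steps as are needed.

($ii$) As $s$ varies, the zones sweep along the action axis. The distance they travel is determined by the dependence on the slow angle, and this distance sets the rate of the drift.

($iii$) For a given $\om$, one resonance $\om_0$ only gives a finite drift. We therefore need infinitely many, and each must work above the {\it same} threshold of speed. This is the main difficulty, because for a resonance of high order the oscillation of $\tau$ is far smaller than the errors of perturbation theory. We use instead an exact symmetry. Multiplying a wall by a constant leaves its motions unchanged in suitable coordinates and rescales their actions. With a dimension count at three values of $s$, this shows that every action is reached by some zone.

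The separation between ($i$) and ($ii$) has a parallel in \cite{BB}, whose fast diffusion is the model for theorem \ref{fast}. Our presentation is also similar: a splitting condition on a window of phases, transitions timed by the visits of the linear flow to that window, and one action functional for all the transitions. The theorem of \cite{BB} itself does not apply, as we have no explicit separatrix. For a single transition we use Mather's change of cohomology class \cite{Mt}, in the form given by Bernard \cite{Be}. Lemma \ref{periodic} is classical Aubry--Mather theory \cite{Ba}; we prove it because our Lagrangian is not smooth. The count of minimizers in lemma \ref{typical} follows Ma\~n\'e \cite{Mn} and Bernard--Contreras \cite{BC}. Sweeping resonances are familiar in physics from modulational diffusion \cite{CLSV}, and orbits that follow slowly varying periodic orbits are used for acceleration in \cite{GT}.

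Section 2 sets up the variational problem. Section 3 states the splitting condition and verifies it for resonant frequencies. Section 4 contains the shadowing theorem and the main results.

\section{Preliminaries}

Throughout, $g$ is at least $C^4$. Put $\langle x\rangle={\rm dist}(x,\Z)$ and write the position of the ball as $y=2a\langle x\rangle$ with $x\in\R$. Then
\begin{equation}\label{lag}
\tfrac18\dot y^2=L(t,x,\dot x)+\frac d{dt}\Big(\tfrac12a\dot a\langle x\rangle^2\Big),
\qquad L=\tfrac12a^2\dot x^2-\tfrac12a\ddot a\langle x\rangle^2 .
\end{equation}
A {\it motion} is a $C^1$ curve $x(t)$ whose momentum $p=a^2\dot x$ is positive and satisfies $\dot p=-a\ddot a\,(x-j)$ whenever $|x-j|<1/2$, $j\in\Z$. A motion is determined by $(x,p)$ at one time.

Motions are orbits of the ball. Indeed $a(x-j)$ is affine in $t$ while $|x-j|<1/2$. At the {\it collision times}, when $x\in\frac12+\Z$, the velocity $\dot y$ jumps from $\dot a+2a\dot x$ to $\dot a-2a\dot x$. The speed $|\dot y|$ differs from $2p/a$ by at most $|\dot a|$, so a motion is escaping exactly when $p\to\infty$.

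Let $\I_{t,t'}(x)=\int_t^{t'}L$. A motion has finitely many collision times in $[t,t']$. Hence, by dominated convergence, for every $\eta\in C^1$,
\begin{equation}\label{firstvar}
\frac d{d\lambda}\Big|_{\lambda=0}\I_{t,t'}(x+\lambda\eta)=p(t')\eta(t')-p(t)\eta(t).
\end{equation}
Set
$$K(a)=\tfrac12\sup a^2+\tfrac32\sup|a\ddot a| .$$
We fix a number $c_*=c_*(g)$, continuous in $g\in C^2$, with $c_*\ge K(a)+1$ for all $\om$ and $A$.

A curve is {\it $c$-minimal} if on every compact subinterval it minimizes $\int(L-c\dot x)$ among $H^1$ curves with the same endpoints modulo $1$.

\begin{lemma}\label{apriori}
Along a $c$-minimal curve defined on an interval of length at least $1$, $p$ is Lipschitz with constant $M=\frac12\sup|a\ddot a|$, and $|p-c|\le K(a)$. If $c>K(a)$, the curve is a motion.
\end{lemma}

\begin{proof}
The potential and its Lipschitz constant in $x$ are bounded by $M$. Minimality gives $|\int p\dot\eta|\le M\int|\eta|$ for test functions $\eta$, which is the first claim.

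On a unit subinterval let $\kappa^{-1}=\int a^{-2}$, and let $\eta$ go from $0$ to $1$ with $\dot\eta=\kappa a^{-2}$. Comparing $x$ with $x\pm\eta$ gives
$$\Big|\kappa\int(p-c)a^{-2}\Big|\le\kappa/2+2M .$$
The left side is the modulus of an average of $p-c$, so $|p-c|\le\kappa/2+3M\le K(a)$. If $c>K(a)$, then $p>0$, and the Euler--Lagrange equation holds away from the collision times.
\end{proof}

Let $\U_c$ be the set of continuous $u:\R\to\R$ with $u(x+1)=u(x)+c$. Let $h_{t,t'}(x,y)$ be the least action of a curve from $(t,x)$ to $(t',y)$. It is attained, grows quadratically in $y-x$, and is continuous in $x,y,\om,A$. For $u\in\U_c$ define
$$\Phi_{t,t'}u(y)=\min_x\big\{u(x)+h_{t,t'}(x,y)\big\}.$$
Then $\Phi_{t,t'}u\in\U_c$. A curve realizing this minimum for some $y$ is a {\it $u$-minimizer} on $[t,t']$. It is $c$-minimal, because any initial piece of it may be translated by an integer. Varying its endpoint in (\ref{firstvar}) shows that, for $c>K(a)$ and $t'-t\ge1$,
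\begin{equation}\label{lip}
y\mapsto\Phi_{t,t'}u(y)-cy\quad\hbox{is $K(a)$-Lipschitz.}
\end{equation}

The following objects play the role of invariant curves.

\begin{definition}
Let $c>K(a)$. A {\rm calibration of class $c$} is a continuous function $S(t,x)$ on $\R^2$, with $S(t,\cdot)\in\U_c$, such that
\begin{equation}\label{dom}
S(t',\gamma(t'))-S(t,\gamma(t))\le\I_{t,t'}(\gamma)
\end{equation}
for all curves $\gamma$ and all $t<t'$, and such that every point of $\R^2$ lies on a curve $\R\to\R$ giving equality for all $t<t'$. These curves are the {\rm leaves} of $S$.
\end{definition}

Leaves are $c$-minimal. Hence they are motions, with $|p-c|\le K(a)$.

\begin{lemma}\label{basic}
$(i)$ Through each point passes exactly one leaf. It depends continuously on the point and has momentum $\partial_xS$. In particular $\int_0^1\partial_xS\,dx=c$. A motion which gives equality in (\ref{dom}) on some interval is a leaf.

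$(ii)$ In the definition it suffices to require leaves through the points of the line $t=0$.

$(iii)$ Consider a sequence of calibrations, normalized by $S(0,0)=0$, whose data $(g,\om,A,c)$ converge, with $g$ converging in $C^2$. If $c>K(a)$ in the limit, a subsequence converges to a calibration for the limit data, and its leaves converge in $C^1_{loc}$.
\end{lemma}

\begin{proof}
Let a motion $x$ give equality near time $t$. Apply (\ref{firstvar}) and (\ref{dom}) on $[t-\epsilon,t]$ and on $[t,t+\epsilon]$, varying $x(t)$. This bounds $S(t,y)-S(t,x(t))$ from above and from below by $p(t)(y-x(t))+o(|y-x(t)|)$. Thus $\partial_xS=p$ there, which gives the uniqueness statements. By lemma \ref{apriori}, leaves through a bounded set are precompact in $C^1_{loc}$. Limits of leaves are leaves, so uniqueness implies continuity.

Under the hypothesis of $(ii)$, the same argument shows that $x(0)\mapsto x(t)$ is continuous. This map commutes with integer translations, so it is onto.

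Finally, $S$ is Lipschitz in $x$ and along leaves, with locally uniform constants. So $(iii)$ follows from Ascoli's theorem.
\end{proof}

\begin{lemma}\label{cross}
Let $S,S'$ be calibrations of classes $c,c'$ for the same wall, and let $x,x'$ be leaves of $S,S'$.

$(i)$ $(c-c')(x(t)-x'(t))$ is bounded below for $t\ge0$.

$(ii)$ If $x(t_0)=x'(t_0)$ and $x\ne x'$, then $x-x'$ changes sign at $t_0$, has no other zero, and is bounded away from $0$ for $|t-t_0|\ge1$.

$(iii)$ If $c=c'$, then $x-x'$ is either a constant integer or takes an integer value at most once.
\end{lemma}

\begin{proof}
By (\ref{dom}), $w=S-S'$ is nondecreasing along $x$ and nonincreasing along $x'$. So
$$W(t)=w(t,x(t))-w(t,x'(t))$$
is nondecreasing. Moreover $W=(c-c')(x-x')+O(1)$, which gives $(i)$, and $|W|\le C|x-x'|$.

In case $(ii)$ we have $W(t_0)=0$. If $W$ had another zero, $x$ would give equality for $S'$ on an interval. It would then be a leaf of $S'$, hence equal to $x'$. So $W$ has no other zero, and it is bounded away from $0$ for $|t-t_0|\ge1$. The sign of $x-x'$ changes because the momenta at $t_0$ differ.

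If $c=c'$, then $W$ vanishes whenever $x-x'\in\Z$. Applying the preceding argument to an integer translate of $x'$ gives $(iii)$.
\end{proof}

\section{The splitting condition}

The condition below asks that each invariant curve be broken at some phase. The phase may depend on the class, and nothing is asked about the size of the splitting.

\begin{condition}\label{cond}
The pair $(g,\om)$ satisfies the {\bf splitting condition} on an interval $J\subset[c_*,\infty)$ if for every $c\in J$ there is a phase $A$ for which the wall (\ref{wall}) has no calibration of class $c$.
\end{condition}

For $j\ge1$ let ${\cal O}_j$ be the set of pairs satisfying the condition on $[c_*,c_*+j]$. By lemma \ref{basic}-$(iii)$ its complement is closed, so
\begin{equation}\label{open}
{\cal O}_j\ \hbox{is open for the topology of}\ C^2(\T^d)\times S^{d-1}.
\end{equation}
It will therefore be enough to verify the condition for rational directions, for which the walls are periodic.

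Let $a$ have period $T$. For integers $P$ and $Q\ge1$ and a leaf $x$, put
$$D_{P,Q}(t)=x(t+QT)-x(t)-P .$$
A {\it $(P,Q)$-loop} is a curve with $D_{P,Q}\equiv0$. Its action is taken over a time interval of length $QT$.

\begin{lemma}\label{periodic}
Let the wall have period $T$.

$(a)$ On each leaf, $D_{P,Q}$ vanishes identically or nowhere. Each calibration has a rotation number $\rho$ such that
\begin{equation}\label{rot}
|x(t+QT)-x(t)-Q\rho|\le1
\end{equation}
for all its leaves and all $t,Q$. This number depends only on the class, and is a nondecreasing function of it.

$(b)$ An irrational rotation number occurs for at most one class.

$(c)$ Let $P/Q$ be in lowest terms. All calibrations with rotation number $P/Q$ have the same periodic leaves, and these minimize the action among $(P,Q)$-loops. If the periodic leaves are finitely many modulo $1$, then $P/Q$ occurs for finitely many classes.

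$(d)$ Let $S^\pm$ be calibrations of classes $c^\pm$, with $\pm D_{P,Q}\ge0$ on all leaves of $S^\pm$. Then $c^+\ge c^-$. If $c^+=c^-$, every leaf of $S^+$ is a $(P,Q)$-loop.
\end{lemma}

\begin{proof}
$(a)$ The curve $x(\cdot+QT)-P$ is a leaf of a translated calibration of the same class. Suppose that $D_{P,Q}$ vanishes somewhere but not identically. By lemma \ref{cross}-$(ii)$ there is $\kappa>0$ such that $D_{P,Q}\ge\kappa$ near one end of $\R$ and $D_{P,Q}\le-\kappa$ near the other. Then
$$D_{jP,jQ}(t)=\sum_{i=0}^{j-1}D_{P,Q}(t+iQT)$$
takes all values in $[-j\kappa,j\kappa]$. For large $j$ this contradicts lemma \ref{cross}-$(iii)$.

Hence for each $Q$ the function $x(t+QT)-x(t)$ stays in one interval $[P,P+1]$. It follows that $\rho=\lim x(jT)/j$ exists and that $Q\rho\in[P,P+1]$, which is (\ref{rot}). Leaves of the same class have the same $\rho$ by lemma \ref{cross}-$(iii)$. Monotonicity follows from lemma \ref{cross}-$(i)$.

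$(b)$ By $(a)$, $D_{P,Q}$ has the sign of $Q\rho-P$ whenever the latter is not zero. If $\rho$ is irrational, the numbers $x(jT)+i$ are therefore ordered like the numbers $j\rho+i$. Thus $x(jT)=j\rho+f(j\rho)$, where $f$ is $1$-periodic and $\theta+f(\theta)$ is monotone. Since $f$ is Riemann integrable, Weyl's theorem shows that the averages of $x(jT)-j\rho$ over $1\le j\le N$ and over $-N\le j\le-1$ have the same limit.

Consequently, for two leaves with rotation number $\rho$, the forward and backward averages of $x(jT)-x'(jT)$ agree. By lemma \ref{cross}-$(ii)$ the leaves cannot meet without coinciding. So any two calibrations with rotation number $\rho$ have the same $\partial_xS$, hence the same class.

$(c)$ Let $m$ be the least action of a $(P,Q)$-loop. Let $x$ be a periodic leaf of $S$ and $\gamma$ any such loop. Since $\gamma-x$ is bounded, (\ref{dom}) over $N$ periods gives $N\I(\gamma)\ge N\I(x)-O(1)$. Hence $\I(x)=m$.

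Now let $x$ be any leaf of a calibration $S$ with rotation number $P/Q$. By $(a)$, the translates $x(\cdot+jQT)-jP$ are monotone and bounded in $j$. As $j\to\pm\infty$ they converge in $C^1_{loc}$ to loops $x^\pm$. These are leaves of limit calibrations, so they have action $m$. The function
$$w(t,x)=S(t+QT,x+P)-S(t,x)$$
is a difference of calibrations and is nonincreasing along $x$. Also
$$w(jQT,x(jQT))=\I_{jQT,(j+1)QT}(x)+O(|D_{P,Q}(jQT)|)\longrightarrow m\qquad(j\to\pm\infty).$$
Therefore $w\equiv m$. So every loop of action $m$ gives equality in (\ref{dom}), and the periodic leaves of any other calibration with this rotation number are leaves of $S$.

Suppose that the periodic leaves cut the line $t=0$ into finitely many gaps modulo $1$. As a function of $x(0)$, $D_{P,Q}(0)$ has a constant sign on each gap. This sign determines $x^-$ and $x^+$, which are the two leaves bounding the gap. If two calibrations have the same signs, their leaves through any point $(0,x)$ are asymptotic to each other. They coincide by lemma \ref{cross}-$(ii)$, so the classes are equal. There are only finitely many choices of signs.

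$(d)$ Let $x^\pm$ now denote the leaves of $S^\pm$ through a point $(0,x)$. Then
$$x^+(QT)\ge x+P\ge x^-(QT).$$
By lemma \ref{cross}-$(ii)$, $\partial_xS^+(0,x)\ge\partial_xS^-(0,x)$. Integration gives $c^+\ge c^-$. Equality forces $x^+=x^-$ for every $x$, so that $D_{P,Q}(0)=0$ on every leaf. We conclude by $(a)$.
\end{proof}

We now specify what ``almost every wall'' means. Let $(e_j)$ be the real Fourier basis of $\T^d$, made of $1$ and the functions $\cos2\pi l\cdot\varphi$, $\sin2\pi l\cdot\varphi$. Fix $g_0\in C^4$ and numbers $\epsilon_j>0$ with $\sum\epsilon_j\|e_j\|_{C^4}<\infty$. Put
\begin{equation}\label{random}
g=g_0+\sum_j\epsilon_j\xi_je_j ,
\end{equation}
where the $\xi_j$ are independent and uniform in $[-1,1]$. If $g_0$ is analytic, or entire, and the $\epsilon_j$ decay fast enough, then so is every $g$ of this form.

Fix a rational direction $\om_0=r/|r|$, with $r\in\Z^d$ primitive, and put $T=|r|$. Choose $k,b\in\Z^d$ with $k\cdot r=0$ and $k\cdot b=1$. The frozen walls
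$$a_s(t)=\exp g(sb+\om_0t)$$
have period $T$ in $t$ and period $1$ in $s$. Two periodic leaves are {\it equivalent} if they differ by a translation $(t,x)\mapsto(t+jT,x+i)$ with $i,j\in\Z$.

\begin{lemma}\label{typical}
Almost surely the following hold.

$(i)$ For every $s\in\R$, no calibration of $a_s$ has three inequivalent periodic leaves.

$(ii)$ For every rational $s$, no calibration of $a_s$ has two inequivalent periodic leaves.

$(iii)$ For distinct rationals $s_1,s_2,s_3\in[0,1)$, there is no pair $(c,\rho)$ such that each $a_{s_i}$ has a calibration of class $c$ and rotation number $\rho$.
\end{lemma}

\begin{proof}
By lemma \ref{basic}-$(iii)$ and (\ref{rot}), each exceptional set of $\xi$ is a countable union of closed sets. We may therefore use Fubini's theorem.

For $(i)$ and $(ii)$, fix the rotation number $P/Q>0$ in lowest terms. Choose $l\in\Z^d$ with $l\cdot r=1$. Let $\zeta\in\R^N$ be the coefficients $\xi_j$ of the basis functions with frequencies $0,l,\dots,3Pl$, and freeze all the others. On each line $t\mapsto sb+\om_0t$, these functions span the $T$-periodic trigonometric polynomials of degree at most $3P$.

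Let $m(\zeta,s)$ be the least action of a $(P,Q)$-loop. Locally in $(\zeta,s)$ we may restrict the minimum to loops with $\int\dot x^2\le C$. Their actions are uniformly $C^2$ in $(\zeta,s)$. So $m$ is locally semiconcave, and the gradient of the action of any minimizing loop is a supergradient of $m$.

We compute this gradient for a periodic leaf. By (\ref{lag}), its action is $\frac18\int\dot y^2$. A variation $\psi(t)$ of $\log a$, with $x$ fixed, changes $y$ by $\psi y$. Since $y$ is piecewise affine and vanishes at the fixed wall, the variation of the action is
\begin{equation}\label{grad}
\tfrac14\int\dot y\,\frac d{dt}(\psi y)\,dt=\sum_{i=1}^Pp(t_i)\psi(t_i),
\end{equation}
where the $t_i$ are the collision times in one period of the leaf.

By lemma \ref{periodic}-$(c)$, the translates of a periodic leaf are leaves of the same calibration. Hence inequivalent periodic leaves have disjoint sets of collision times modulo $T$. Trigonometric polynomials of degree $3P$ take arbitrary values at $3P$ points, and $p>0$. So for two or three inequivalent leaves the functionals (\ref{grad}) are linearly independent.

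With two such leaves, $m(\cdot,s)$ is not differentiable at $\zeta$. This happens on a null set for each $s$, which proves $(ii)$. With three, the superdifferential of $m$ at $(\zeta,s)$ has dimension at least $2$. For a locally semiconcave function on $\R^{N+1}$, the set of such points has $\sigma$-finite $(N-1)$-dimensional Hausdorff measure \cite{AAC}. Its projection to $\R^N$ is null, which proves $(i)$.

For $(iii)$, let $\xi',\xi''$ be the coefficients of $\cos2\pi k\cdot\varphi$ and $\sin2\pi k\cdot\varphi$, with weights $\epsilon',\epsilon''$. Since $k\cdot(sb+\om_0t)=s$, their only effect on $a_s$ is to multiply it by the constant
\begin{equation}\label{scale}
\lambda_s=\exp\big(\epsilon'\xi'\cos2\pi s+\epsilon''\xi''\sin2\pi s\big).
\end{equation}
This multiplies $L$, $K(a_s)$, the calibrations and their classes by $\lambda_s^2$. It changes neither the leaves nor the rotation numbers. In particular $(i)$ does not depend on $(\xi',\xi'')$. Freeze the other coefficients at values for which $(i)$ holds.

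Let $\Gamma\subset\R^3$ be the set of triples $(\log c_1,\log c_2,\log c_3)$ such that, for $\xi'=\xi''=0$, the walls $a_{s_i}$ have calibrations of classes $c_i$ with a common rotation number. By $(i)$ and lemma \ref{periodic}-$(c)$, the rational rotation numbers contribute a countable set. By lemma \ref{periodic}-$(a),(b)$, each irrational one contributes at most one point, and these points are totally ordered coordinatewise. They are thus a Lipschitz function of the sum of their coordinates. Hence the image of $\Gamma$ in the plane $\R^3/\R(1,1,1)$ has zero area.

If $(iii)$ fails for $s_1,s_2,s_3$, this image contains the class of the vector $(-2\log\lambda_{s_i})_{i=1,2,3}$. That class is a linear function of $(\xi',\xi'')$. The function is invertible, because three distinct points of a circle are not collinear. So $(iii)$ fails only on a null set.
\end{proof}

\begin{lemma}\label{resonant}
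Almost surely, for every rational direction $\om_0$, the pair $(g,\om_0)$ satisfies the splitting condition on $[c_*,\infty)$.
\end{lemma}

\begin{proof}
There are countably many rational directions, so we may fix one and assume the conclusions of lemma \ref{typical}. Suppose that for some $c\ge c_*$ every $a_s$ has a calibration of class $c$. Its rotation number $\rho(s)$ is continuous, by (\ref{rot}) and lemma \ref{basic}-$(iii)$. It is constant on no interval, by lemma \ref{typical}-$(iii)$.

Choose $P/Q$ strictly between two values of $\rho$. The open sets $\{\rho>P/Q\}$ and $\{\rho<P/Q\}$ are nonempty and their union is dense in $\R$. So their closures meet at some $s_0$. Passing to the limit from each set, we obtain calibrations $S^\pm$ of $a_{s_0}$, both of class $c$, with $\pm D_{P,Q}\ge0$. By lemma \ref{periodic}-$(d)$ all leaves of $S^+$ are periodic. This contradicts lemma \ref{typical}-$(i)$.
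\end{proof}

The next lemma measures how far a resonance zone travels in one beat. Put
$$\tau(s)=\int_0^Ta_s(t)^{-2}dt ,$$
and choose $s_*<s^*\le s_*+1$ with $\tau(s_*)=\max\tau$ and $\tau(s^*)=\min\tau$. A {\it staircase} from $c_0$ to $c_m$ consists of numbers $s_*<s_1<\dots<s_m<s^*$ and $c_0<\dots<c_m$ such that $a_{s_i}$ has no calibration with class in $[c_{i-1},c_i]$.

\begin{lemma}\label{stair}
Assume the conclusions of lemma \ref{typical}. If $c_*\le c<c'$ and
\begin{equation}\label{gain}
(c'+c_*)\min\tau+1\le(c-c_*)\max\tau ,
\end{equation}
then there is a staircase from $c$ to $c'$.
\end{lemma}

\begin{proof}
Choose an integer $P$ between $(c'+c_*)\min\tau$ and $(c-c_*)\max\tau$, and write $D=D_{P,1}$. Since $\dot x=p/a^2$, a calibration of $a_s$ of class $\bar c$ has $|\rho-\bar c\,\tau(s)|<c_*\tau(s)$. So $\rho>P$ when $s=s_*$ and $\bar c\ge c$, and $\rho<P$ when $s=s^*$ and $\bar c\le c'$.

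For $s\in[s_*,s^*]$ let $R(s)\ge c$ be the supremum of the endpoints of staircases from $c$ with all $s_i<s$. The empty staircase is allowed. The function $R$ is nondecreasing and left continuous. If $R(s^*)>c'$, we conclude by truncating a staircase. Suppose then that $R(s^*)\le c'$.

For $s>s_*$, the wall $a_s$ has a calibration of class $R(s)$. Otherwise lemma \ref{basic}-$(iii)$ would exclude calibrations for all nearby phases and classes, and one more step would lead beyond $R(s)$ before the phase $s$.

Let $s_0$ be the infimum of those $s\in(s_*,s^*]$ for which some calibration of class $R(s)$ has $D\le0$ on all leaves. The point $s^*$ is one of them. By compactness, $a_{s_0}$ has a calibration $S^-$ with $D\le0$ and class at least $R(s_0)$. In particular $s_0>s_*$.

Let $s\in(s_*,s_0)$ be rational, and take a calibration of class $R(s)$. By lemma \ref{typical}-$(ii)$, $D(0)$ has at most one zero modulo $1$ as a function of $x(0)$. So $D$ does not take both signs, and $D\ge0$ by the definition of $s_0$. Letting $s\uparrow s_0$, we get a calibration $S^+$ of $a_{s_0}$ of class $R(s_0)$ with $D\ge0$.

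By lemma \ref{periodic}-$(d)$, the classes of $S^+$ and $S^-$ are equal and all leaves of $S^+$ are periodic. This contradicts lemma \ref{typical}-$(i)$.
\end{proof}

\section{The shadowing theorem}

We first treat a single transition. The function $g$ is fixed.

\begin{lemma}\label{step}
Suppose that the wall with frequency $\om_0$ and phase $A_0$ has no calibration of class $c_0\ge c_*$. Then there are $n\ge1$ and $\sigma>0$ with the following property. Let $\om$, $A$ and $c,c'\ge c_*$ be $\sigma$-close to $\om_0$, $A_0$ and $c_0$. Let $u\in\U_c$ be such that $u(x)-cx$ is $c_*$-Lipschitz, and put $u_0=\Phi_{-n,0}u$ for the wall $(\om,A)$. Then there is $\chi\in\U_1$ such that every $(u_0+(c'-c)\chi)$-minimizer on $[0,n]$ starts at a point near which $\chi$ is constant.
\end{lemma}

\begin{proof}
The part played in \cite{BB} by the homoclinic function is played here by
$$B(x)=\min_y\big\{u_0(x)+h_{0,n}(x,y)-\Phi_{0,n}u_0(y)\big\}\ge0 .$$
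This function is $1$-periodic. Its zeros are the positions at time $0$ of the $u$-minimizers on $[-n,n]$.

We claim that for some $n$ and for $(\om,A,c)=(\om_0,A_0,c_0)$, no $u$ has $B\equiv0$. Otherwise choose such a $u_n$ for every $n$, and set
$$S_n(t,x)=\Phi_{-n,t}u_n(x)-\Phi_{-n,0}u_n(0).$$
These functions satisfy (\ref{dom}). They are equi-Lipschitz on compact sets, by (\ref{lip}), (\ref{dom}) and lemma \ref{apriori}. Through every point $(0,x)$ passes a $c_0$-minimal curve giving equality on $[-n,n]$. By lemma \ref{basic}-$(ii)$, a limit of the $S_n$ is a calibration of class $c_0$. This is a contradiction.

Fix such an $n$. Modulo constants, the functions $u(x)-cx$ range over a compact set, and $\max B$ is continuous in $(\om,A,c,u)$. Hence there is $\delta>0$ such that $\max B>\delta$ whenever $\sigma$ is small. Choose a closed interval $G$ of positive length on which $B\ge\delta$. Let $\chi\in\U_1$ be nondecreasing and locally constant outside $G+\Z$.

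Let $x_1$ be the starting point of a $(u_0+(c'-c)\chi)$-minimizer ending at $y$. Let $x_0$ be that of a $u_0$-minimizer ending at $y$. By lemma \ref{apriori}, $|x_1-x_0|\le C$, where $C$ depends only on $g,c_0,n$ when $\sigma\le1$. The minimality of $x_1$ gives
$$B(x_1)\le|c'-c|\,|\chi(x_1)-\chi(x_0)|\le2\sigma(C+1).$$
This is less than $\delta$ if $\sigma$ is small. So $x_1\notin G+\Z$.
\end{proof}

Given a wall $(\om,A)$, we say that the transition $c\to c'$ at time $t$ is {\it admissible with duration $n$} if $(\om,A+\om t,c,c')$ satisfies the hypotheses of lemma \ref{step} for some $(\om_0,A_0,c_0)$ and the corresponding $n,\sigma$.

\begin{theorem}\label{shadow}
Let $0=t_0<t_1<\dots$ and $c_0,c_1,\ldots\ge c_*$ be finite or infinite sequences. Suppose that for each $i\ge1$ the transition $c_{i-1}\to c_i$ at time $t_i$ is admissible with duration $n_i$, and that
$$t_i-t_{i-1}\ge n_i+1,\qquad t_{i+1}-t_i\ge n_i+1 .$$
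Then there is a motion on $[0,\infty)$ with $|p-c_i|\le K(a)$ on $[t_i,t_{i+1}]$ for every $i$. For a finite sequence the last interval is a half-line.
\end{theorem}

\begin{proof}
Put $v_0(x)=c_0x$ and, inductively,
$$v_i=\Phi_{t_{i-1},t_i}v_{i-1}+(c_i-c_{i-1})\chi_i\in\U_{c_i}.$$
Here $\chi_i$ is given by lemma \ref{step}, with the origin of time moved to $t_i$, for $u=\Phi_{t_{i-1},t_i-n_i}v_{i-1}$. This $u$ is allowed by (\ref{lip}).

Fix $N$. Let $\bar t=t_{N+1}$, or let $\bar t$ be any large time if $N$ is the last index. Consider the functional
$$F(x)=v_0(x(0))+\I_{0,\bar t}(x)+\sum_{i=1}^N(c_i-c_{i-1})\chi_i(x(t_i))$$
on curves with $x(\bar t)=0$. We obtain a minimizer by working backwards. Take a $v_N$-minimizer on $[t_N,\bar t\,]$ ending at $0$, then a $v_{N-1}$-minimizer on $[t_{N-1},t_N]$ ending where the former starts, and so on.

By lemma \ref{apriori} the $i$-th piece is a motion with $|p-c_i|\le K(a)$. Its restriction to $[t_i,t_i+n_i]$ is still a $v_i$-minimizer, so $\chi_i$ is constant near $x(t_i)$. The sum in $F$ is therefore constant under small variations of $x$. By (\ref{firstvar}), $p$ is continuous at each $t_i$, and $x$ is a motion on $[0,\bar t\,]$.

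Now let $\bar t\to\infty$. On compact time intervals the momenta are bounded, equi-Lipschitz and at least $1$. After integer translations, a subsequence converges in $C^1_{loc}$ to the required motion.
\end{proof}

Call the pair $(g,\om)$ {\it unstable} if $\om$ has rationally independent components and the following holds. For every phase $A$ and every continuous function $C:[0,\infty)\to[c_*,\infty)$, there are a motion and an increasing homeomorphism $\theta$ of $[0,\infty)$ such that
$$|p(t)-C(\theta(t))|\le c_*\qquad\hbox{for all }t\ge0 .$$
Taking $C\to\infty$ gives an escaping orbit for every phase. Other choices give unbounded orbits which return infinitely often to a bounded speed.

\begin{theorem}\label{main}
Let $d\ge2$.

$(i)$ For almost every $g$ in (\ref{random}), the pair $(g,\om)$ is unstable for all $\om$ in a dense $G_\delta$ subset of $S^{d-1}$.

$(ii)$ For all $\om$ in a dense $G_\delta$ subset of $S^{d-1}$, the pair $(g,\om)$ is unstable for almost every $g$ in (\ref{random}).

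$(iii)$ Let $h>0$, and let ${\cal A}_h$ be the Banach space of real analytic functions with norm $\sum_l|\hat g_l|e^{h|l|}<\infty$. The unstable pairs contain a dense $G_\delta$ subset of ${\cal A}_h\times S^{d-1}$.
\end{theorem}

\begin{proof}
We first show that $(g,\om)$ is unstable if it belongs to every ${\cal O}_j$ and $\om$ is rationally independent. Lemma \ref{step} then applies, with $\om_0=\om$, to every $c_0\ge c_*$ and a suitable phase $A_0$.

For each integer $j\ge0$, cover the compact set $C([j,j+1])$ by finitely many of the resulting intervals $(c_0-\sigma,c_0+\sigma)$. Choose $0=\theta_0<\theta_1<\dots\to\infty$ so finely that each $C([\theta_{i-1},\theta_i])$ lies in one such interval and has diameter at most $1$. Put $c_i=C(\theta_i)$. Every half-orbit of the linear flow is dense in $\T^d$. So we can choose successively times $t_i$ satisfying the hypotheses of theorem \ref{shadow}. That theorem gives the motion, and we take $\theta$ piecewise linear with $\theta(t_i)=\theta_i$.

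The rationally independent vectors form a dense $G_\delta$ subset of $S^{d-1}$. It remains to examine $\bigcap_j{\cal O}_j$.

For $(i)$, take $g$ as in lemma \ref{resonant}. By (\ref{open}), the set $\{\om:(g,\om)\in{\cal O}_j\}$ is open. It contains all rational directions, so it is dense. We conclude by Baire's theorem.

For $(ii)$, let $\pi_j(\om)$ be the probability that $(g,\om)\in{\cal O}_j$. By (\ref{open}) and Fatou's lemma, $\pi_j$ is lower semicontinuous. It equals $1$ at rational directions. So $\bigcap_j\{\pi_j>1-1/j\}$ is a dense $G_\delta$. Since the sets ${\cal O}_j$ decrease, every $\pi_j$ equals $1$ on it.

For $(iii)$, the set ${\cal O}_j$ is open in ${\cal A}_h\times S^{d-1}$. It is dense by lemma \ref{resonant}, applied to an arbitrary $g_0\in{\cal A}_h$ with $\sum_i\epsilon_i\|e_i\|_{{\cal A}_h}$ as small as we please.
\end{proof}

Our last result is the counterpart of the fast diffusion of \cite{BB}. We use the notation $k,\tau$ of section 3.

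\begin{theorem}\label{fast}
Let $d=2$. For almost every $g$ in (\ref{random}) and every rational direction $\om_0$ we have
$$\Lambda:=\max\tau/\min\tau>1 ,$$
and the following holds. Let $1<\Lambda'<\Lambda$, let $c$ be large enough, and let $N\ge1$. Then for every $\om\ne\om_0$ close enough to $\om_0$ and every phase $A$, there is a motion with $|p(0)-c|\le c_*$ and
$$|p(t)-(\Lambda')^Nc|\le c_*\qquad\hbox{for all}\quad t\ge\frac{N+1}{|k\cdot\om|}.$$
\end{theorem}

\begin{proof}
By (\ref{scale}), $\tau(0)=\tau(1/2)$ holds for at most one value of $\xi'$ when the other coefficients are fixed. So $\Lambda>1$ almost surely.

Assume the conclusions of lemma \ref{typical}. They are unchanged if $(k,b)$ is replaced by $(-k,-b)$, so it suffices to treat $k\cdot\om>0$. For all large $c$, (\ref{gain}) holds with $c'=\Lambda'c$. Lemma \ref{stair} then gives a staircase from $(\Lambda')^{j-1}c$ to $(\Lambda')^jc$ for each $j=1,\dots,N$.

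Consider one step $(s_i,[c_{i-1},c_i])$ of one of these staircases. Apply lemma \ref{step} at $(\om_0,s_ib)$ to every class of the compact interval $[c_{i-1},c_i]$. This divides the step into finitely many transitions. Altogether we obtain a finite list of transitions, together with numbers $n$ and $\sigma>0$, none of which depends on $\om$ or $A$. Each transition is admissible, with duration at most $n$, as soon as $\om$ is $\sigma$-close to $\om_0$ and $A+\om t$ is $\sigma$-close to the corresponding point $s_ib$.

The slow angle $s(t)=k\cdot(A+\om t)$ reaches $s_*$ modulo $1$ within time $1/|k\cdot\om|$. We climb one staircase during each of its next $N$ turns. When $s(t)=s_i$ modulo $1$, the point $A+\om t$ lies on the closed orbit of $\om_0$ through $s_ib$, because $d=2$ and $k$ is primitive. If $\om$ is close to $\om_0$, the point passes $\sigma$-close to $s_ib$ within time $T$. It does so again after each of as many further periods $T$ as we wish.

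We place the transitions of that step at such times, at least $n+1$ apart. They occupy a time bounded independently of $\om$, whereas the time between consecutive steps tends to infinity as $\om\to\om_0$. So for $\om$ close to $\om_0$ the hypotheses of theorem \ref{shadow} hold, and the last transition takes place before time $(N+1)/|k\cdot\om|$.
\end{proof}

\begin{remark}
The rate $|k\cdot\om|\log\Lambda'$ is computed from the averages of $a^{-2}$ over the fast angle. The size $\delta$ of the splitting only decides how close $\om$ must be to $\om_0$.
\end{remark}

\begin{remark}
Some restriction on $g$ is necessary in theorem \ref{main}, since a function of one angle gives a periodic wall. The frequencies cannot be Diophantine when $g$ is analytic, by \cite{Z2}. Our proof gives no lower bound on $\delta$. It therefore yields no explicit arithmetic condition on $\om$, and it does not decide the case of a prescribed trigonometric polynomial $g$.
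\end{remark}

\begin{thebibliography}{CLSV}

\bibitem[AAC]{AAC} G. Alberti, L. Ambrosio, P. Cannarsa, On the singularities of convex functions, Manuscripta Math. 76 (1992).

\bibitem[Ba]{Ba} V. Bangert, Mather sets for twist maps and geodesics on tori, Dynamics Reported 1 (1988).

\bibitem[Be]{Be} P. Bernard, The dynamics of pseudographs in convex Hamiltonian systems, J. Amer. Math. Soc. 21 (2008).

\bibitem[BC]{BC} P. Bernard, G. Contreras, A generic property of families of Lagrangian systems, Ann. of Math. 167 (2008).

\bibitem[BB]{BB} M. Berti, P. Bolle, Fast Arnold diffusion in three time scale systems, arXiv preprint (2001).

\bibitem[CZ]{CZ} L. Chierchia, E. Zehnder, Asymptotic expansions of quasiperiodic solutions, Ann. Scuola Norm. Sup. Pisa 16 (1989).

\bibitem[CLSV]{CLSV} B. V. Chirikov, M. A. Lieberman, D. L. Shepelyansky, F. M. Vivaldi, A theory of modulational diffusion, Physica D 14 (1985).

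\bibitem[GT]{GT} V. Gelfreich, D. Turaev, Unbounded energy growth in Hamiltonian systems with a slowly varying parameter, Comm. Math. Phys. 283 (2008).

\bibitem[KO]{KO} M. Kunze, R. Ortega, Escaping orbits are rare in the quasi-periodic Fermi--Ulam ping-pong, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[LL]{LL} S. Laederich, M. Levi, Invariant curves and time-dependent potentials, Ergodic Theory Dynam. Systems 11 (1991).

\bibitem[LM]{LM} J. Lamas, S. Mar\`o, Breaking of invariant curves: from the Fermi--Ulam map to the breathing circle billiard, arXiv:2605.19493.

\bibitem[LZ]{LZ} M. Levi, E. Zehnder, Boundedness of solutions for quasiperiodic potentials, SIAM J. Math. Anal. 26 (1995).

\bibitem[Mn]{Mn} R. Ma\~n\'e, Generic properties and problems of minimizing measures of Lagrangian systems, Nonlinearity 9 (1996).

\bibitem[Mt]{Mt} J. N. Mather, Variational construction of orbits of twist diffeomorphisms, J. Amer. Math. Soc. 4 (1991).

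\bibitem[P]{P} L. D. Pustyl'nikov, On Ulam's problem, Theoret. and Math. Phys. 57 (1983).

\bibitem[U]{U} S. Ulam, On some statistical properties of dynamical systems, Proc. Fourth Berkeley Symposium, vol. 3 (1961).

\bibitem[Z1]{Z1} V. Zharnitsky, Instability in Fermi--Ulam `ping-pong' problem, Nonlinearity 11 (1998).

\bibitem[Z2]{Z2} V. Zharnitsky, Invariant curve theorem for quasiperiodic twist mappings and stability of motion in the Fermi--Ulam problem, Nonlinearity 13 (2000).

\end{thebibliography}

\end{document}
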